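\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\fJ}{\mathfrak J}\newcommand{\fO}{\mathfrak O}\newcommand{\fM}{\mathfrak M}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\vol}{vol}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Cl}{\mathrm{Cl}}

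\title{\sffamily\bfseries The average $12$-torsion of quadratic fields\\ with a given number of ramified primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the average $12$-torsion of the class group over quadratic fields with exactly $t$ ramified primes, for every $t\ge2$. These are the families in which Gerth extended the Cohen--Lenstra heuristics to the prime $2$. We show that in them the $3$-torsion is uncorrelated with the entire R\'edei matrix and, as $t\to\infty$, with the $8$-rank.
\end{abstract}

\section{Introduction}
\subsection{Main results}
Let $\Cl^+(D)$ be the narrow class group of $\Q(\sqrt D)$ and let $h_n(D):=\#\Cl^+(D)[n]$. Let $\cD_t^\pm(X)$ be the set of fundamental discriminants $0<\pm D\le X$ with exactly $t$ prime factors, and let $\E_t^\pm$ denote the average over this set. Put $\mathcal E(X):=\log\log\log X/\log\log X$.

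\begin{theorem}\label{t12}
For every $t\ge2$ we have
\[
\E_t^-\,h_{12}=2^{t+1}-2+O_t(\mathcal E(X)),\qquad
\E_t^+\,h_{12}=2^{t}-\tfrac23+O_t(\mathcal E(X)).
\]
\end{theorem}

Gerth \cite{Gerth} arrived at his extension of the Cohen--Lenstra heuristics \cite{CL} by averaging over these sets, letting first $X$ and then $t$ tend to infinity. The heuristics treat $2\Cl^+(D)[2^\infty]$ and $\Cl^+(D)[3^\infty]$ as independent random groups. Over all discriminants, the distribution of the first group is known by work of Fouvry--Kl\"uners \cite{FK} and Smith \cite{Smith}. For the second, Davenport--Heilbronn \cite{DH} showed that $h_3$ has mean
\[
\mu_-:=2\quad(D<0),\qquad \mu_+:=4/3\quad(D>0).
\]

Koymans--Lemke Oliver--Sofos--Thorne \cite{KLST} were the first to treat two primes at once: they found the average of $h_6$. However, $h_2(D)=2^{\omega(D)-1}$ is fixed by genus theory, so $h_6$ does not see the random group $2\Cl^+(D)[2^\infty]$. The smallest $n$ for which $h_n$ sees both random groups is $12$. Here Koymans--Pagano--Sofos \cite{KPS} proved an upper bound of the right order over all discriminants. For discriminants with few prime factors, sieve bounds involving $h_3$ are due to Belabas--Fouvry \cite{BF} and Taniguchi--Thorne \cite{TT}.

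Theorem \ref{t12} comes from a finer statement. Let $D$ be odd with prime factors $p_1<\dots<p_t$. Its \emph{pattern} is the list of the residues $p_i\bmod4$ and the Legendre symbols $(p_i/p_j)$ with $i<j$. The pattern determines the R\'edei matrix, and hence the $4$-rank $r_4$ of $\Cl^+(D)$.

\begin{theorem}\label{tpat}
Let $t\ge2$. The average of $h_3(D)$ over those $D\in\cD_t^\pm(X)$ with any given pattern compatible with the sign is $\mu_\pm+O_t(\mathcal E(X))$.
\end{theorem}

In particular, whatever the R\'edei matrix, at least $1/2$ of the imaginary fields and $5/6$ of the real fields have class number prime to $3$. In Gerth's double limit we also reach the $8$-rank $r_8$, which is not determined by Legendre symbols.

\begin{theorem}\label{t24}
For every function $F$ with $|F(r_4,r_8)|\le4^{r_4}$ we have
\[
\limsup_{X\to\infty}\big|\E_t^\pm\,F(r_4,r_8)(h_3-\mu_\pm)\big|\ll1/t.
\]
In particular $\E_t^\pm h_{24}=(\E_t^\pm h_8)(\E_t^\pm h_3)\big(1+O(1/t)+o_{X\to\infty}(1)\big)$.
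\end{theorem}

The method also applies to a positive proportion of all discriminants.

\begin{theorem}\label{tpos}
There is $\delta_0>0$ with the following property. Let $D$ run over the fundamental discriminants $0<\pm D\le X$ that are prime to $6$ and have a prime factor larger than $X^{1-\delta_0}$. Then
\[
\sum_Dh_{12}(D)=\mu_\pm\sum_Dh_4(D)+O(X),\qquad \sum_Dh_4(D)\gg X\log X.
\]
\end{theorem}

We do not obtain the average of $h_{12}$ over all discriminants, because we cannot control the Legendre symbols when $D$ has several large prime factors. Nor do we reach $t=1$ or the $16$-rank.

All four theorems rest on the following bilinear estimate.

\begin{theorem}\label{tbil}
There are absolute constants $\delta,C>0$ such that, for $2\le P\le N^\delta$ and all complex numbers $\beta_{r,n}$ and $\gamma_{r,p}(\pm1)$ of modulus at most $1$,
\[
\sum_{r\le N^\delta}\ \sum_{P<p\le2P}\ \sum_{\substack{N<\pm n\le2N\\ r\mid n}}
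\beta_{r,n}\,\gamma_{r,p}\Big(\Big(\frac np\Big)\Big)\big(h_3(pn)-\mu_\pm\big)\ll P^{1-\delta}N(\log N)^C.
\]
Here $p$ is prime and $pn$ runs over fundamental discriminants prime to $6$.
\end{theorem}

\subsection{Overview of this paper}
The argument of \cite{KLST} uses a level of distribution for $h_3$. Information of that kind cannot isolate discriminants with $t$ prime factors, because of the parity problem. We instead split off a small prime factor and apply Cauchy--Schwarz, as in the criterion of Daboussi, K\'atai and Bourgain--Sarnak--Ziegler \cite{BSZ}. We then need an upper bound, \emph{with the correct constant}, for the number of pairs of binary cubic forms $f,g$ with
\[
\Disc f=pn,\qquad\Disc g=qn.
\]

This is proved in \S\ref{scor}. We fix the leading coefficient of $g$. The syzygy of $g$ then gives a point on the centre of the Clifford algebra of $f$, suitably twisted, and such points correspond to pairs of $3\times3$ matrices by work of Heerema \cite{Hee} and Haile \cite{Hai}. These matrices span an isotropic plane in an $8$-dimensional quadratic space. The count becomes an integral over closed orbits of $\mathrm{PU}(2,1)\subset\SO(4,4)$, and these orbits equidistribute with a power saving by the theorem of Einsiedler--Margulis--Venkatesh \cite{EMV}. This use of closed orbits is in the spirit of Ellenberg--Venkatesh \cite{EV}.

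Equidistribution gives no upper bound high in the cusp. In \S\ref{sthin} we bound the pairs that lie there by an elementary argument, which also controls large values of $h_3$; for earlier bounds on its second moment see Heath-Brown--Pierce \cite{HBP}. Theorem \ref{tbil} is proved in \S\ref{sbil}, and the other theorems in \S\ref{sav}.

Throughout, $\ell$ denotes a prime, $\zeta:=e^{2\pi i/3}$, and $c>0$ in an exponent is a small absolute constant. We fix a sign, write $\mu=\mu_\pm$, and view $\overline\Q$ inside $\mathbb C$.

\section{An upper bound for pairs of cubic forms}\label{sthin}
\subsection{Initial observations}
For $g=ax^3+bx^2y+cxy^2+dy^3$, let $\Hess g$ and $J_g$ be the covariants with leading coefficients $b^2-3ac$ and $2b^3-9abc+27a^2d$. They satisfy
\begin{equation}\label{syz}
J_g^2=4(\Hess g)^3-27\Disc(g)\,g^2.
\end{equation}
A \emph{class} is an $\SL_2(\Z)$-class of irreducible integral binary cubic forms. For fundamental $D$ there are $h^*(D):=h_3(D)-1$ classes of discriminant $D$, all with trivial stabilizer.

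A class is \emph{$Y$-balanced} if it contains a form with coefficients at most $Y|D|^{1/4}$ in size. Let $h^\flat(D)$ count these classes. Then
\begin{equation}\label{bal}
\sum_{|D|\le X}\big(h^*(D)-h^\flat(D)\big)\ll XY^{-2/3}.
\end{equation}
Indeed, by reduction theory each remaining class meets a box with sides $\asymp X^{1/4}(y^{-3},y^{-1},y,y^3)$ for some dyadic $y\gg Y^{1/3}$, and it has $\gg y^2$ representatives there. Irreducibility forces the first side to be $\gg1$, so the box contains $O(X)$ forms.

In this section $p,q$ are coprime squarefree integers with $pq\ne1$, and $k:=\Q(\sqrt{pq})$. We write $A\lesssim B$ for $A\ll(|pq|Y\log N)^{O(1)}B$. Let $f,g$ be irreducible forms with fundamental discriminants $pn,qn$, where $n$ is prime to $6pq$, $|n|\asymp N$ and $|n|>3|pq|$.

Choose $\rho$ with $27\rho^2=-pq^4n$. By \eqref{syz} there are linear forms $L_\pm,G_\pm$ with
\begin{equation}\label{LG}
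\begin{aligned}
L_+^3-L_-^3&=\rho qf,&9L_+L_-&=q^2\Hess f,\\
G_+^3-G_-^3&=\rho pg,&9G_+G_-&=pq\Hess g.
\end{aligned}
\end{equation}
Then $27(L_+^3+L_-^3)=\pm q^3J_f$ and $27(G_+^3+G_-^3)=\pm(pq)^{3/2}J_g$. Also $\det(L_+,L_-)=\pm\rho$ and $\det(G_+,G_-)=\pm\rho\sqrt{p/q}$. The forms $3L_\pm,3G_\pm$ have algebraic integer coefficients. They have unit content away from $6pq$, since the Hessians do.

The cubic fields of $f$ and $g$ have different quadratic resolvents, so $fg$ has Galois group $S_3\times S_3$. Hence the commutator subgroup of $\mathrm{Gal}(\overline\Q/\Q)$ multiplies $L_+$ and $G_+$ by arbitrary independent cube roots of unity. Adjusting an automorphism that fixes $\rho$ and moves $\sqrt{pq}$, we obtain $\sigma$ with
\[
\sigma L_\pm=L_\pm,\qquad\sigma G_\pm=-G_\mp,\qquad\sigma\sqrt{pq}=-\sqrt{pq}.
\]

Let $\cT$ be the two-dimensional $k$-space of pairs
\[
s=(s_+,s_-)=\big(\alpha L_+(u)G_+(z),\ \alpha'L_-(u)G_-(z)\big),\qquad\alpha\in k(\rho),
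\]
where $\alpha'$ is the conjugate of $\alpha$ over $k$. It does not depend on the nonzero vectors $u,z\in\Q^2$. Put $s^\sigma:=(\sigma s_-,\sigma s_+)$ and $\|s\|:=\max|s_\pm|$. We call $(f,g)$ \emph{$\epsilon$-thin} if, for some choice in \eqref{LG}, there is a nonzero $s\in\cT$ with algebraic integer entries and
\[
\|s\|\,\|s^\sigma\|\le\epsilon\sqrt N.
\]

For a prime $\fl\mid\ell$ of $k$, let $\nu_\fl(s)$ be the least valuation of $s_\pm$ at a place above $\fl$, where $\ell$ has valuation $1$. Suppose that $\ell\nmid6pq$. If $\ell\nmid n$, then $\nu_\fl(s)\in\Z$. If $\ell\mid n$, then $\fl$ ramifies in $k(\rho)$, both entries have valuation $\nu_\fl(s)\in\frac12\Z$, and in the residue field
\begin{equation}\label{sign}
(s_+/s_-)^3\equiv(-1)^{2\nu_\fl(s)}.
\end{equation}
By Minkowski's bound we can scale any $s\ne0$ by $k^\times$ so that it is \emph{normalized}. This means that $s$ is integral and that, for some integer $M\lesssim1$ divisible by $210pq$, we have $\nu_\fl(s)<1$ for $\ell\nmid M$ and $\nu_\fl(s)\ll v_\ell(M)$ for $\ell\mid M$. If $s$ was already integral, the scaling multiplies $\|s\|\|s^\sigma\|$ by a factor $\lesssim1$.

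\subsection{Counting thin pairs}
\begin{proposition}\label{pthin}
Fix $p,q$ and let $n$ vary. For $\epsilon\lesssim1$, the number of $\epsilon$-thin pairs of $Y$-balanced classes is $\lesssim\epsilon^2N$. Moreover, there is $\epsilon\lesssim1$ for which every pair is $\epsilon$-thin.
\end{proposition}

\begin{proof}
The integral elements of $\cT$ contain the $\cO_{k(\rho)}$-module generated by the pairs $9(L_+(u)G_+(z),L_-(u)G_-(z))$ with $u,z\in\Z^2$. By Gauss's lemma and \eqref{LG}, this lattice of rank $4$ has covolume $\lesssim|\Disc k(\rho)|^{1/2}\lesssim N$ for the norm $\max(\|s\|,\|s^\sigma\|)$. Minkowski's theorem gives the second assertion.

For the first, take $s$ normalized. Multiplying by a unit, we may assume that $\log(\|s\|/\|s^\sigma\|)$ is $\lesssim1$ in absolute value. So it suffices to fix $M$ and dyadic ranges $\|s\|\asymp S_1$, $\|s^\sigma\|\asymp S_2$ with $S_1S_2=\epsilon\sqrt N$. Choose balanced representatives $f,g$, so that $L_\pm,G_\pm$ have coefficients $\lesssim N^{1/4}$.

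\emph{An identity.} For $u,z\in\Z^2$ put $s_1:=s$, $s_2:=s^\sigma$ and $s_3:=(G_+(z),G_-(z))$. For a monomial $y$ in the symbols $s_{i\pm},L_\pm(u)$ write $[y]:=(y-y')/\rho$, where $y'$ has all signs reversed. With indices modulo $3$, define
\[
a_i:=[s_{i+}^3],\quad v:=[s_{1+}s_{2+}s_{3+}],\quad x_i:=[L_+(u)s_{i+1,+}s_{i+2,-}],\quad\Delta:=v^3-a_1a_2a_3.
\]
Each of these monomials $y$ lies in $k(\rho)$ and has conjugate $y'$. So all the numbers lie in $M^{-O(1)}\cO_k$. Applying $\sigma$ shows that $v$, $x_3$ and $a_3=pg(z)$ are rational, and that $a_2=-\sigma a_1$ and $x_2=-\sigma x_1$. We have $a_1\ne0$, since some automorphism fixing $\zeta$ multiplies $s_+/s_-$ by $\zeta$. Moreover
\begin{equation}\label{burk}
a_1x_1^3+a_2x_2^3+a_3x_3^3-3vx_1x_2x_3=\Delta\,qf(u).
\end{equation}
This is a formal identity, a twisted form of the equation of the Burkhardt quartic. To check it, use homogeneity to set $\rho=s_{i+}s_{i-}=L_+L_-=1$, and compare the coefficients of $L_+^3$ and $L_+$.

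\emph{The choice of $z$.} Regard $\rho^3\Delta$ as a cubic form in $s_{3\pm}$. In characteristic other than $3$ it cannot vanish identically when $s_1,s_2\ne0$. Otherwise the cube $v^3$ would be a multiple of the squarefree form $a_3$, giving $v=0$ and $a_1a_2=0$; but $v=0$ forces each of $s_1,s_2$ to have exactly one zero entry, and then $a_1a_2\neq0$.

By the Nullstellensatz, the form $\Delta(z)$ therefore has a coefficient of size $\gtrsim\epsilon^3N^{3/4}$. In the same way its content is prime to every $\ell\nmid Mn$, and has valuation $O(v_\ell(M))$ at $\ell\mid M$.

Let $\mathcal S$ be the set of primes that divide $M$ or the numerator of $a_1a_2\mathrm{Res}(v,g)$. The resultant is nonzero as $g$ is irreducible, and $\#\mathcal S\lesssim1$. By Brun's sieve there is $z=(j,1)$ with $|j|\lesssim1$ such that:
\begin{itemize}
\item at each $\ell\in\mathcal S$, each of $v(z),g(z),\Delta(z)$ has the same valuation as the content of the form, up to $O(1)$ if $\ell\le7$;
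\item $j$ has distance at least $1/2$ from the roots of $\Delta(\cdot,1)$.
\end{itemize}
Fix this $z$. Then $|\Delta|\gtrsim\epsilon^3N^{3/4}$, and for $|u|\le1$ we have
\begin{equation}\label{sizes}
\begin{gathered}
a_1\lesssim S_1^3/\sqrt N,\qquad a_2\lesssim S_2^3/\sqrt N,\qquad a_3\lesssim N^{1/4},\qquad 0\ne v\lesssim\epsilon N^{1/4},\\
x_1\lesssim S_2,\qquad x_2\lesssim S_1,\qquad x_3\lesssim\epsilon N^{1/4}.
\end{gathered}
\end{equation}

\emph{A lattice containing $(x_1,x_3)$.} Let $\ell^e\,\|\,\Delta$ with $e\ge1$ and $\ell\nmid M$. Suppose first that $\ell\nmid v$. Then $a_1a_2a_3$ is a unit. Over an unramified extension, the left side of \eqref{burk} is congruent modulo $\ell^e$ to a product of three independent linear forms. By Gauss's lemma there are $e_1+e_2+e_3=e$ such that the $i$-th form is divisible by $\ell^{e_i}$ for all $u$.

Suppose instead that $\ell\mid v$. Then $\ell\in\mathcal S$, so $\ell\nmid a_3$ and $\ell$ divides the contents of $v$ and $\Delta$. Hence $\ell\mid n$ and $s_{1+}s_{2+}$ has valuation at least $1$. As $s$ is normalized, $s_1$ and $s_2$ both have valuation $\frac12$. By \eqref{sign}, $a_1$ and $a_2$ have valuation $1$. So $e=2$, and \eqref{burk} gives $\ell\mid x_3$.

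Let $r$ be the product of the primes of the second kind. We have shown that, given $(a_1,a_3,v)$, all the vectors $(x_1,x_3)$ lie in one of $\lesssim\tau_3(\Delta)$ sublattices of $M^{-O(1)}(\cO_k\times\Z)$, each of covolume $\gtrsim|\Delta|/r$. Here $\tau_3$ is applied to the numerator.

\emph{The count.} As $u$ varies, these vectors span a plane, and the plane determines $(f,g)$ up to $O(1)$ choices. Indeed, by \eqref{burk} it determines the cubic field of $f$, hence $n$ and the class of $f$ up to two choices, and then the linear map $u\mapsto(x_1,x_2,x_3)$. The coefficients of this map determine the products $m_im_j$ for $i\ne j$, where $m_i:=s_{i+}s_{i-}\neq0$. This gives $\pm\Hess g(z)$, which together with $g(z)$ and $n$ determines the cubic field of $g$.

The box for $(x_1,x_3)$ in \eqref{sizes} has volume $\lesssim\epsilon^2N^{3/4}$. Either its lattice points lie in a single plane, or there are $\lesssim r/\epsilon$ of them. So each lattice gives $\lesssim(r/\epsilon)^2$ planes.

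For given $r$ there are $\lesssim\epsilon^3\sqrt N/r^2$ choices of $a_1$ and $\lesssim\epsilon N^{1/4}/r$ choices of $v$, since both are nonzero multiples of $r$. The number $\Delta$ is linear in $a_3$, and the greatest common divisor of its two coefficients divides $r^2M^{O(1)}$. So the sum of $\tau_3(\Delta)$ over $a_3$ is $\lesssim\tau_3(r^2)N^{1/4}$ by Shiu's theorem \cite{Shiu}. The total is $\lesssim\epsilon^2N\sum_{r\lesssim N}\tau_3(r^2)/r\lesssim\epsilon^2N$.
\end{proof}

\begin{lemma}\label{ltail}
For $K\ge1$ we have, summing over fundamental discriminants prime to $6$,
\[
\sum_{|D|\le X,\ h_3(D)>K}h_3(D)\ll X(\log X)^{O(1)}K^{-c}.
\]
\end{lemma}

\begin{proof}
Proposition \ref{pthin} with $(p,q)=(1,-3)$ gives $\sum h^\flat(D)h^\flat(-3D)\ll X(Y\log X)^{O(1)}$. We may assume $K\ge12$. If $h_3(D)>K$, then Scholz's reflection theorem gives $h^*(-3D)\ge h_3(D)/4$. Hence
\[
h_3(D)\ll(h^*-h^\flat)(D)+(h^*-h^\flat)(-3D)+K^{-1}h^\flat(D)h^\flat(-3D).
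\]
Now use \eqref{bal} and take $Y$ to be a small power of $K$.
\end{proof}

\section{A correlation estimate for cubic fields}\label{scor}
\subsection{Statement and first reduction}
Let $Y:=N^\eta$, where $\eta>0$ is a small absolute constant chosen last. Let $p\equiv q\pmod8$ be distinct primes in $[5,Y]$, and let $r\le Y$ be squarefree and prime to $6pq$. The symbol $\lesssim$ now hides powers of $Y$. Define $\cN_\ell\subset\Z_\ell$ as follows:
\begin{itemize}
\item $\cN_2=p+4\Z_2$ and $\cN_3=\Z_3^\times$;
\item for $\ell\in\{p,q\}$, the set $\cN_\ell$ is either coset of the squares in $\Z_\ell^\times$;
\item $\cN_\ell=\ell\Z_\ell^\times$ for $\ell\mid r$, and $\cN_\ell=\Z_\ell\setminus\ell^2\Z_\ell$ for all other $\ell$.
\end{itemize}
Let $\cN$ be the set of integers lying in every $\cN_\ell$. Let $\psi_\ell(n)$ be $\ell/(\ell+1)$ if $\ell\mid n$ and $1$ otherwise, and let $\psi:=\prod_\ell\psi_\ell$. Fix a smooth function $\phi_0\ge0$ that is supported on $\pm[\frac12,3]$ and equals $1$ on $\pm[1,2]$. Put
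\[
\fM:=N\int_\R\phi_0\cdot\prod_\ell\int_{\cN_\ell}\psi_\ell.
\]

\begin{theorem}\label{tcor}
We have
\[
\sum_{n\in\cN}\phi_0(n/N)\psi(n)h^\flat(pn)h^\flat(qn)\le(\mu-1)^2\fM+O(N/Y).
\]
\end{theorem}

We count each class of $g$ together with many primitive vectors $z$, using local weights. For $\ell\nmid6pq$, let $w_\ell(g,z)$ be the indicator of $\ell\nmid\gcd(g(z),\Hess g(z))$. For $\ell\mid6pq$, let it be the indicator of $\ell^2\nmid g(z)$, divided by its mean over primitive $z\in\Z_\ell^2$. In all cases the mean over primitive $z$ is $\psi_\ell(n)$. Put $T:=Y^{C_0}$ and
\[
w_\infty(g,z):=\frac1{T^2}\,\phi_1\Big(\frac{g(z)}{T^3|\Disc g|^{1/4}},\frac{\Hess g(z)}{T^2|\Disc g|^{1/2}}\Big).
\]
Here $\phi_1\ge0$ is a fixed smooth function with compact support in $(0,\infty)\times\R$. The integral of $w_\infty$ over $z\in\R^2$ does not depend on $g$, and we scale $\phi_1$ to make it $\pi^2/6$. For balanced $g$, M\"obius inversion and lattice point counting give
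\begin{equation}\label{zsum}
\sum_{z\in\Z^2}\prod_vw_v(g,z)=\psi(n)\big(1+O(1/Y)\big),
\end{equation}
provided that the constant $C_0$ is large.

For $f$ we use a smooth partition of unity. It gives a function $\phi\ge0$ on real forms, homogeneous of degree $0$, such that $\sum_{\gamma\in\SL_2(\Z)}\phi(\gamma f)\le1$, with equality for balanced $f$. On forms of discriminant $\pm1$, its support and its derivatives are bounded by $Y^{O(1)}$.

Moving $z$ to $(1,0)$, we record the pair $(g,z)$ by $(a,m,U):=(g(z),\Hess g(z),J_g(z))$. These numbers determine $g$ up to the substitutions $x\mapsto x+\tau y$. Since $g$ corresponds to a maximal cubic ring, only integral $\tau$ preserve integrality, both over $\Z$ and over $\Z_\ell$. For a fixed integer $a\asymp T^3(qN)^{1/4}$ we are thus counting points $b=(f,m,U)$ on the variety
\[
\cB=\cB_a:\qquad p(U^2-4m^3)=-27qa^2\Disc f\ne0.
\]
Set $n:=\Disc f/p$. Let $w_\ell(b):=w_\ell(g,(1,0))$ if $f$ is $\ell$-integral, $n\in\cN_\ell$, and $(a,m,U)$ comes from a form $g$ over $\Z_\ell$. Otherwise let $w_\ell(b):=0$. Let $w_\infty(b):=\phi_0(n/N)\phi(f)w_\infty(g,(1,0))$ and $w:=\prod_vw_v$. We give $\cB$ the gauge form that it carries as a hypersurface.

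Fix $\epsilon_0:=Y^{-C_1}$, with $C_1$ so large that there are $O(N/Y)$ pairs of balanced classes that are $\epsilon_0$-thin.

\begin{proposition}\label{pB}
Let $b\in\cB_a(\Q)$ run over the points that come from pairs of balanced classes that are not $\epsilon_0$-thin. Then
\[
\sum_bw(b)\le\big(1+O(1/Y)\big)\int_{\cB_a(\A)}w.
\]
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{tcor}]
By \eqref{zsum} it suffices to sum the integral over $a$. Give the triples $(n,f,g)$ the measure $dn\,(df/d\Disc f)(dg/d\Disc g)$. Dividing by $da\,d\tau$ gives a rational multiple of the gauge form on $\cB_a$. So the integral equals $\prod_v\sigma_v(a)$, where $\sigma_v(a)$ is the density at $a$ of the weighted local measure.

The densities of forms with respect to the discriminant are those of the Davenport--Heilbronn theorem, and they are constant on odd fundamental discriminants. They are $d_\ell=1-\ell^{-2}$ for odd $\ell$, $d_2=3/2$, and, modulo $\SL_2(\Z)$, $d_\infty=\pi^2/12$ or $\pi^2/36$ for the negative or positive sign. Thus $\prod_vd_v=\mu-1$. Averaging over $z$, and using Siegel's mean value formula at the real place, we get
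\[
\int_{\Z_\ell}\sigma_\ell=d_\ell^2\int_{\cN_\ell}\psi_\ell,\qquad\int_\R\sigma_\infty\le d_\infty^2N\int_\R\phi_0.
\]

For $\ell\nmid6pq$, the number $\sigma_\ell(a)$ depends only on whether $\ell\mid a$. For units $a$ this follows by scaling $g$. If $\ell\mid a$, then the second coefficient of $g$ is a unit, so $\Disc g$ is a measure-preserving function of the last coefficient. It follows that $\sigma_\ell(a)=1+O(\gcd(a,\ell)/\ell^2)$ for $\ell\nmid6pqr$. For $\ell\mid6pq$ the function $\sigma_\ell$ has period $\ell^2$, and $\sigma_\infty$ is smooth at the scale $T^3(qN)^{1/4}$. Expanding the product and summing over progressions gives
\[
\sum_a\prod_v\sigma_v(a)=\prod_v\int\sigma_v+O(N/Y)\le(\mu-1)^2\fM+O(N/Y).\qedhere
\]
\end{proof}

The rest of this section proves Proposition \ref{pB} for a fixed $a$.

\subsection{Pairs of matrices}
Let $F:=\Q(\sqrt{-3pq})$. No prime dividing $6pq$ splits in $F$. Let $*$ be the adjoint involution on $M_3(F)$ for the Hermitian form $\mathrm{diag}(1,1,-1)$, and let $H$ be the projective unitary group of this form. It acts by conjugation on
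\[
V:=\{\theta\in M_3(F):\theta^*=\theta,\ \tr\theta=0\},
\]
and it preserves the form $Q(\theta):=a^{-2}\tr\theta^2$, which has signature $(4,4)$. Over $\overline\Q$ this is the adjoint representation of $\mathrm{PGL}_3$.

Let $\cX$ be the variety of linearly independent pairs $x=(\theta_1,\theta_2)\in V^2$ that span a totally isotropic plane. Write $\theta(u):=u_1\theta_1+u_2\theta_2$. Define $\kappa\in V$ and $\pi(x):=(f,m,U)$ by
\[
\det\theta(u)=p^2qa^2f(u),\qquad\kappa:=\frac{3(\theta_1\theta_2-\theta_2\theta_1)}{pa\sqrt{-3pq}},\qquad\det(\lambda-\kappa)=\lambda^3-3m\lambda-U.
\]

\begin{lemma}\label{ltors}
The map $\pi$ makes $\{x\in\cX:\Disc f\ne0\}$ an $H$-torsor over $\cB$. The quotient of an $\SO(Q)$-invariant gauge form on $\cX$ by a gauge form on $H$ is a rational multiple of the gauge form on $\cB$. The divisor $\Disc f=0$ on $\cX$ is geometrically reduced and irreducible.
\end{lemma}

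\begin{proof}
The first assertion is essentially in \cite{Hai,Hee}; here is a direct proof. Over $\overline\Q$, using $\GL_2$ and $H$, assume that $\det\theta(u)=u_1^3+u_2^3$ and $\theta_1=\mathrm{diag}(\zeta^j)_{j\bmod3}$. The equations $\tr\theta_1^i\theta_2=0$ for $i=0,1,2$ say that $\theta_2$ has zero diagonal. Let $y_j$ and $y_j'$ be its entries in positions $(j,j+1)$ and $(j+1,j)$. The remaining equations say that $y_jy_j'=\alpha\zeta^j$ for some $\alpha$, and that $\prod y_j+\prod y_j'=1$.

Put $\beta:=\prod y_j-\prod y_j'$. Then $\beta^2=1-4\alpha^3$, and each solution $(\alpha,\beta)$ gives exactly one orbit of the diagonal torus, which acts freely. The commutator has characteristic polynomial $\lambda^3-3m_0\lambda-U_0$ with $m_0=3\zeta\alpha$ and $U_0=(1-\zeta)^3\beta$. So the equation reads $U_0^2-4m_0^3=-27=\Disc(\det\theta(u))$. After scaling, this is the equation of $\cB$.

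The function $\Disc f$ is prime in the coordinate ring of the hypersurface containing $\cB$. So every unit on $\cB$ is a constant times a power of $\Disc f$. Both gauge forms have weight $10$ under scaling of $x$, so their ratio is constant.

Finally, $\cX$ is the quotient of $\mathrm{Spin}(Q)$ by a connected group without characters, so its ring of regular functions is factorial. An irreducible factor of $\Disc f$ is $H$-invariant and descends to a unit on $\cB$. It is therefore a constant multiple of $\Disc f$.
\end{proof}

We need an explicit point of each fibre. Given $b$, take a corresponding form $g$ and take $L_\pm,G_\pm$ as in \eqref{LG}. From now on $G_\pm$ without an argument means $G_\pm(1,0)$. Put
\[
B_j:=\zeta^jG_+-\zeta^{-j}G_-,\qquad B_j':=\zeta^jG_++\zeta^{-j}G_-,
\]
so that $\sum B_j=0$ and $\prod B_j=\rho pa$. Let $\theta(u)$ act on vectors $\xi=(\xi_0,\xi_1,\xi_2)$ by
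\begin{equation}\label{model}
(\theta(u)\xi)_j=\frac{pa}{B_j}\big(L_+(u)\xi_{j-1}-L_-(u)\xi_{j+1}\big).
\end{equation}
Then $\tr\theta(u)^2=0$, $\det\theta(u)=p^2qa^2f(u)$ and $\kappa=\pm3\,\mathrm{diag}(B_j')/\sqrt{pq}$. After replacing $(G_+,G_-)$ by $(-G_-,-G_+)$ if necessary, this pair lies over $b$. So every pair over $b$ is conjugate to \eqref{model} over an algebraic closure.

Note that $B_i'-B_j'=\pm\sqrt{-3}\,B_h$ when $\{h,i,j\}=\{0,1,2\}$. Interpolation in $\kappa$, followed by multiplication by the $\theta_i$, therefore gives the following.
\begin{itemize}
\item[$(\dagger)$] In the model \eqref{model}, the nine matrix units are polynomials of bounded degree in $\theta_1/a$ and $\theta_2/a$. If $w_\infty(b)\ne0$, the coefficients can be taken $\lesssim1$. If $\ell\mid6pq$ and $w_\ell(b)\ne0$, these coefficients and the entries of the $\theta_i$ have $\ell$-adic size at most $\ell^{O(1)}$.
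\end{itemize}
Here we use that the bounds for the $B_j$ from above, and for their product from below, bound each $B_j$ from below.

\subsection{Lattices}
Call $x\in\cX(\Q_\ell)$ \emph{good} if $w_\ell(\pi(x))\ne0$, where for $\ell\mid r$ we drop the condition $\ell\mid n$. For $\ell\nmid6pq$ this says that $f,m,U$ are integral and that
\begin{equation}\label{good}
\ell^2\nmid\Disc f,\qquad\ell\nmid\gcd(a,m).
\end{equation}
Indeed, an integral $g$ then exists: take its second coefficient to be $U/2m$ if $\ell\mid a$, and $0$ otherwise.

\begin{lemma}\label{llat}
To each good $x$ one can attach a lattice $\Lambda=\Lambda_\ell(x)\subset V\otimes\Q_\ell$ containing $\theta_1,\theta_2$. The assignment is $H(\Q_\ell)$-equivariant and $\GL_2(\Z_\ell)$-invariant, and it has the following properties.
\begin{enumerate}
\item[(a)] Let $\ell\nmid6pq$. Then $Q$ is unimodular on $\Lambda$, and $f,m,U$ are integral polynomials on $\Lambda^2$. Every $x'\in\cX\cap\Lambda^2$ satisfying \eqref{good} has $\Lambda_\ell(x')=\Lambda$. The other $x'$ have relative measure $O(\gcd(a,\ell)/\ell^2)$.
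\item[(b)] Let $\ell\mid6pq$. Then $\ell^{O(1)}Q$ is integral on $\Lambda$, and its discriminant has valuation $O(1)$. Every $x'\in\cX$ congruent to $x$ modulo $\ell^{O(1)}\Lambda$ has the same weight and the same lattice as $x$.
\item[(c)] Let $\ell\nmid6pq$. The stabilizer of $\Lambda$ in $\mathrm{SU}_3(\Q_\ell)$ has index at least $\varphi(\ell^{v_\ell(a)})/6$ in a compact subgroup.
\end{enumerate}
Moreover, every $b\in\cB(\Q)$ with $w(b)\ne0$ lies in $\pi(\cX(\Q))$.
\end{lemma}

\begin{proof}
Write $R:=\cO_F\otimes\Z_\ell$.

\emph{Primes $\ell\mid6pq$.} Let $\cO(x)$ be the $R$-algebra generated by $\ell^C\theta_1$ and $\ell^C\theta_2$, for a large constant $C$, and let $\Lambda:=\ell^{-C}(\cO(x)\cap V)$. By $(\dagger)$ this algebra is an order whose discriminant has bounded valuation. By Nakayama's lemma it is unchanged when its generators are changed modulo $\ell\cO(x)$. This gives (b).

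\emph{Primes $\ell\nmid6pq$.} Let $O$ be the ring of integers of a finite extension of $\Q_\ell$ over which $x$ becomes \eqref{model}. Put
\[
W:=\{\xi\in O^3:\xi_1\equiv\xi_2\bmod\rho\},\qquad W_0:=O\cdot(1,0,0),\qquad W':=W_0+aW,
\]
\[
\fO:=\End W\cap\End W',\qquad\fJ:=\{y:yW\subset W',\ yW'\subset aW\}.
\]
Then $\fJ$ is an ideal of $\fO$ with $\fJ^2\subset a\fO$. On $\fJ$, traces are divisible by $a$ and determinants by $a^2$. If $\ell\nmid a$, then $\fJ=\fO=\End W$.

We claim that $\theta_1,\theta_2\in\fJ$. This is clear if $\ell\nmid an$. If $\ell\mid an$, then $\ell\nmid m$, for otherwise $\ell\nmid a$ and $U^2$ would have valuation $1$. So $G_\pm$ are units. After changing $L_\pm$ and $G_\pm$ by cube roots of unity, we may assume that $L_+\equiv L_-\bmod\rho$ and that $B_0$ is $\rho a$ times a unit. Then $B_1$ and $B_2$ are units with $B_1\equiv-B_2\bmod\rho$, and the claim follows from \eqref{model}. Since $\det(L_+,L_-)=\pm\rho$, the same formula shows that in this case
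\begin{itemize}
\item the zeroth columns of $\theta_1/a$ and $\theta_2/a$ form a basis of $W/W_0$;
\item the zeroth rows of $\theta_1$ and $\theta_2$ form a basis of its dual.
\end{itemize}

If $\ell\nmid a$, let $\cO(x)$ be the $R$-algebra generated by $\theta_1,\theta_2$. It acts absolutely irreducibly on the reduction of $W$. Indeed, $\theta(u)^3=\det\theta(u)$, so a one-dimensional constituent would make $f$ a cube modulo $\ell$. Hence $\cO(x)\otimes_RO=\fO$ by Burnside's theorem.

If $\ell\mid a$, then $\kappa$ has exactly one simple eigenvalue modulo $\ell$. The corresponding idempotent $e\in\Z_\ell[\kappa]$ is the projection to $W_0$. Let $\cO(x)$ be the $R$-span of $e$, $e\theta_i$, $\theta_ie$ and $\theta_ie\theta_j/a$. The two bases above show that again $\cO(x)\otimes_RO=\fO$.

In both cases $\cO(x)$ is stable under $*$, and we define
\[
\Lambda:=\Z_\ell\theta_1+\Z_\ell\theta_2+a(\cO(x)\cap V)\subset\fJ.
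\]
The properties of $\fJ$ show that $Q,f,m,U$ are integral. The form $Q$ has discriminant $a^4$ on $a(\cO(x)\cap V)$, up to a unit, and this sublattice has index $\ell^{2v_\ell(a)}$ in $\Lambda$. So $\Lambda$ is unimodular. If $x'\in\Lambda^2$ is good, then the generators of $\cO(x')$ lie in $\fO$, because $\fJ^2\subset a\fO$. Comparing discriminants gives $\cO(x')=\cO(x)$ and then $\Lambda_\ell(x')=\Lambda$.

For $\ell\nmid a$, the measure bound in (a) follows from the last part of Lemma \ref{ltors} and the Lang--Weil bound. It is uniform because, over an unramified extension, all the data become the split ones up to units. For $\ell\mid a$, the polynomials $m$ and $\Disc f$ have valuation $0$ and at most $1$ at the point $x$. So \eqref{good} fails only on a proper subvariety, of bounded degree, of the smooth irreducible reduction of $\cX$.

For (c), let $\ell\mid a$. The stabilizer of $\Lambda$ lies in the stabilizer of $\cO(x)$. The latter contains $y^{-2}e+y(1-e)$ for every $y\in R$ of norm $1$. This element scales $e\theta_i$ by $y^{-3}$ and $\theta_ie$ by $y^3$, so it preserves $\Lambda$ only if $y^6\equiv1\bmod a$.

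\emph{Rational points.} By the Hasse principle for adjoint groups \cite[Chapter 6]{PR}, it suffices to show that the torsor $\pi^{-1}(b)$ is trivial at every place. Twisting by it gives an algebra of degree $3$ over $F$, with unitary involution, that contains a pair over $b$. At primes that do not split in $F$ we have $H^1(\Q_\ell,H)=0$. At split primes, the construction above gives an Azumaya order or an idempotent of rank one, so the algebra is split. At the real place the trace form is isotropic, so the involution is not the definite one.
\end{proof}

A \emph{global lattice} is a lattice $\Lambda\subset V$ all of whose completions have the form $\Lambda_\ell(x_\ell)$. By (c), strong approximation, and the Kazhdan--Margulis lower bound for covolumes,
\begin{equation}\label{vol}
\text{the stabilizer of a global lattice has covolume}\gg N^{1/10}\text{ in }H(\R).
\end{equation}

At the real place, choose a smooth $\Phi_\infty\ge0$ on $\cX(\R)$ with $\int_{H(\R)}\Phi_\infty(hx)\,dh=w_\infty(\pi(x))$. The support of $w_\infty$ is covered by the images of one fixed compact set under the substitutions $a\gamma\in\GL_2(\R)$ with $\|\gamma^{\pm1}\|\lesssim1$. So we may assume that, as a function of $x/a$, the support and the derivatives of $\Phi_\infty$ are $\lesssim1$.

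\subsection{Short vectors come from thin pairs}
Write $\min\Lambda$ for the length of a shortest nonzero vector of $\Lambda$.

\begin{lemma}\label{lshort}
Let $x\in\cX(\Q)$ lie over a point with $w(b)\ne0$ that comes from a pair of classes $(f,g)$. Let $\Lambda$ be its global lattice, and let $h\in H(\R)$ satisfy $\Phi_\infty(hx)\ne0$. Suppose that $\min(h\Lambda)<a/E$, where $E$ exceeds a large power of $Y$. Then $(f,g)$ is $\epsilon$-thin for some $\epsilon\lesssim1/E$.
\end{lemma}

\begin{proof}
Write the short vector as $pa\Theta$, and let $\Pi$ be the plane spanned by $x$. By Lemma \ref{llat} and \eqref{good}, the pair $x$ generates a subgroup of index $\lesssim1$ in $\Lambda\cap\Pi$. So $\Theta\notin\Pi$. The values of $Q$ on $\Lambda$ have denominator $\lesssim1$, so $\Theta$ is isotropic and orthogonal to $\Pi$.

In the model \eqref{model} write
\[
(\Theta\xi)_j=z_j\xi_j+B_j^{-1}\big(y_{j+1}\xi_{j-1}+y'_{j-1}\xi_{j+1}\big).
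\]
Orthogonality to $\Pi$ says that $\sum B_jy_j=\sum B_jy_j'=0$. So, modulo $\Pi$,
\[
y_j=\beta B_j',\qquad y_j'=\beta'B_j',\qquad z_j=\zeta^j\gamma-\zeta^{-j}\gamma'.
\]
As $\sum B_jB_j'^2=3\rho pa$, we have $\tr\Theta^2=6(\beta\beta'-\gamma\gamma')$. Hence the matrix
\[
\mathsf R=\begin{pmatrix}R_{++}&R_{+-}\\R_{-+}&R_{--}\end{pmatrix}:=\frac\rho{\sqrt{pq}}\begin{pmatrix}\gamma'&\beta'\\\beta&\gamma\end{pmatrix}
\]
has rank one. By $(\dagger)$ its entries are $\lesssim\sqrt N/E$.

\emph{Rationality.} The traces of $\Theta\kappa$, $\Theta\kappa^2$ and $\Theta(\kappa\theta(u)+\theta(u)\kappa)$ are rational. In coordinates,
\[
\gamma G_--\gamma'G_+\in\sqrt{pq}\,\Q,\qquad\gamma G_+^2-\gamma'G_-^2\in\Q,\qquad\beta L_-(u)-\beta'L_+(u)\in\sqrt{pq}\,\Q.
\]
By \eqref{LG}, $\sqrt{pq}\,(G_-^2,G_+^2)=(G_+(z'),G_-(z'))$ for some $z'\in\Q^2$ independent of $(1,0)$. Therefore
\[
\frac{R_{++}G_+(z)-R_{--}G_-(z)}\rho\in\Q,\qquad\frac{R_{+-}L_+(u)-R_{-+}L_-(u)}\rho\in\Q\qquad(u,z\in\Q^2).
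\]
These conditions define a four-dimensional $\Q$-space. It contains $s\otimes s^\sigma$ for all $s\in\cT$, because the numbers $v$ and $x_3$ of \S\ref{sthin} are rational. So it is the space of Hermitian tensors on $\cT$. Since $\mathsf R$ has rank one, $\mathsf R=\lambda\,s\otimes s^\sigma$ with $\lambda\in\Q^\times$ and $s$ normalized.

\emph{Integrality.} It remains to show that $\lambda$ has denominator $\lesssim1$. At $\ell\mid6pq$, the entries of $\mathsf R$ have valuation at least $-O(1)$. At other primes, $\Theta$ lies in $\End W$ modulo $\Pi$. If $\ell\nmid n$, it follows that $\mathsf R$ is integral, since the $B_j'$ are not all congruent.

If $\ell\mid n$, then $\Theta$ differs from an integral matrix by a map $\xi\mapsto\rho^{-1}(\xi_1-\xi_2)\,\omega$ with $\omega\in W$. With the normalization of Lemma \ref{llat} we read off, modulo $O$,
\[
z_0\equiv y_2\equiv y_1'\equiv0,\qquad z_1\equiv\omega_1/\rho,\qquad y_0\equiv y_0'\equiv-\sqrt{-3}\,G_+\omega_1/\rho.
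\]
So each of $\beta,\beta',\gamma,\gamma'$ is congruent to $\omega_1/(\sqrt{-3}\rho)$. Undoing the normalization multiplies them by cube roots of unity. Thus the entries of $\mathsf R$ are integral, and their cubes are congruent to one another.

This gives $v_\ell(\lambda)\ge-O(v_\ell(M))$ for $\ell\mid M$. For $\ell\nmid M$ it gives $v_\ell(\lambda)\ge0$, unless $\ell\mid n$, both $s$ and $s^\sigma$ have valuation $\frac12$, and the entries of $\mathsf R$ are units. But then \eqref{sign} gives $R_{++}^3\equiv-R_{+-}^3$, a contradiction.
\end{proof}

\subsection{Equidistribution}
We use \cite[Theorem 1.3]{EMV} in the following form. Let $H_0\subset\SL_8(\R)$ be connected and semisimple, without compact factors and with finite centralizer. There are $c,d,V_0>0$ with this property. For each closed orbit $H_0\Lambda$ in the space of unimodular lattices and each $V_1\ge V_0$, there is a group $H_0\subset S\subset\SL_8(\R)$ such that $S\Lambda$ is closed of volume at most $V_1$. Moreover, the averages of any $\Psi\in C_c^\infty$ over the two orbits differ by at most $V_1^{-c}\mathcal S_d(\Psi)$, where $\mathcal S_d$ is a Sobolev norm.

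Put $Z:=Y^{C_2}$ and $E:=Z^{C_3}$. The constants $C_2$, $C_3$ and $1/\eta$ are chosen large, in this order.

\begin{lemma}\label{lequi}
Let $\Lambda$ be a global lattice and let $\Lambda'\subset\Lambda$ have index $Z^{O(1)}$. Then
\[
\int\mathbf 1_{\min(h\Lambda)\ge a/E}\sum_{x\in\cX\cap\Lambda'^2}\Phi_\infty(hx)\,dh
=\int_{\cX(\A)}\Phi_\infty\otimes\mathbf 1_{(\Lambda'\otimes\widehat\Z)^2}+O(Z^{O(1)}E^{-c}).
\]
On the left we use the invariant probability measure on $H(\R)$ modulo the common stabilizer of $\Lambda$ and $\Lambda'$. On the right we use the Tamagawa measure.
\end{lemma}

\begin{proof}
The lattice $\Lambda'/a$ has covolume $Z^{\pm O(1)}$; rescale it to covolume $1$. Bound the indicator above and below by smooth cutoffs in $\min(h\Lambda')$. Extend $\Phi_\infty$ to a neighbourhood of $\cX(\R)$ of relative width $Z^{-O(1)}$. Because the values of $Q$ on $\Lambda'$ are discrete, this adds no terms for any lattice isometric to $\Lambda'$. We obtain test functions on the space of lattices with Sobolev norm $E^{O(1)}$.

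Apply the theorem above with $H_0=H(\R)$ and $V_1=N^{1/20}$. The Lie algebra of $S$ acts irreducibly, so it is semisimple. The list of irreducible representations of dimension $8$ shows that it is $\mathfrak{su}(2,1)$, $\mathfrak{so}(4,4)$ or $\mathfrak{sl}_8$. The first is excluded by \eqref{vol}. The last is excluded because the discreteness of $Q$ keeps our orbit out of a ball of radius $Z^{-O(1)}$. So, with an error $E^{O(1)}N^{-c}$, we may average over $\SO(4,4)^\circ$ instead. (Other components of $S$ preserve $\cX(\R)$ and its measure, so they do not affect what follows.)

Without the cutoff, this average is the integral on the right. This is the Siegel--Weil mean value formula \cite[Chapter 4]{Weil}, combined with strong approximation. Indeed, $\mathrm{Spin}(Q)$ is transitive on the points of $\cX$ over $\Q$ and over each $\Q_v$. The stabilizer is a semidirect product of a unipotent group with $\mathrm{Spin}_4$, so it has Tamagawa number $1$.

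To bound the part removed by the cutoff, unfold the sum over $x$, and let $\Pi$ be the plane of $x$. As in Lemma \ref{lshort}, a short vector lies in $\Pi^\perp$. If it lies in $\Pi$, then $x$ generates a subgroup of $\Lambda'\cap\Pi$ of index $j\ge EZ^{-O(1)}$. The gauge form has weight $\det^5$ under $\GL_2$, so index $j$ accounts for a proportion $O(j^{-3})$ of the integral.

Otherwise the lattice $(\Lambda'\cap\Pi^\perp)/(\Lambda'\cap\Pi)$, scaled to covolume $1$, has a vector of length at most $Z^{O(1)}/E$. This lattice is distributed according to the invariant measure on a closed orbit of $\SO(2,2)^\circ$, which acts irreducibly on $\R^4$. By quantitative non-divergence (\cite{KM}; see \cite[\S3]{EMV}), this event has probability $O(Z^{O(1)}E^{-c})$.
\end{proof}

\subsection{Proof of Proposition \ref{pB}}
Each adelic point $b$ with $w(b)\neq0$ determines an $H(\A_f)$-orbit of global lattices. It suffices to prove the inequality with both sides restricted to the orbit of one lattice $\Lambda$. Let $\mathcal K\subset H(\A_f)$ be its stabilizer. Put
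\[
\Phi_\ell(x):=w_\ell(\pi(x))\mathbf 1_{\Lambda_\ell(x)=\Lambda\otimes\Z_\ell},\qquad\Phi:=\prod_v\Phi_v.
\]
By Lemmas \ref{ltors} and \ref{llat}, and with Tamagawa measures throughout,
\begin{equation}\label{unfold}
\vol(\mathcal K)\sum_bw(b)=\int_{H(\A)/H(\Q)}\sum_{x\in\cX(\Q)}\Phi(hx)\,dh,\qquad
\vol(\mathcal K)\int w=\int_{\cX(\A)}\Phi.
\end{equation}
Parts (a) and (b) of Lemma \ref{llat} show that $\int\Phi\gtrsim1$. The volume of $H(\A)/H(\Q)$ is $1$ by Ono's formula \cite{Ono}. Indeed, the character group of the centre of $\mathrm{SU}_3$ is $\Z/3\Z$ twisted by $F$, and it has neither invariants nor locally trivial cohomology classes.

Now restrict the first identity to the points $b$ in the proposition. By Lemma \ref{lshort} we may insert the cutoff of Lemma \ref{lequi} on the right. Having done so, we drop the restriction on $b$, by positivity.

For $x\in\Lambda^2$, let $\mathfrak b(x)$ be the product of the primes $\ell\nmid6pqr$ at which \eqref{good} fails. The product of the $\Phi_\ell(x)$ over $\ell\nmid6pqr$ is
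\[
\mathbf 1_{\mathfrak b(x)=1}\le\Big(\sum_{d\mid\mathfrak b(x),\ d\le Z}\mu_{\text{M\"ob}}(d)\Big)^2.
\]
By Lemma \ref{llat}(a), using this majorant increases $\int\Phi$ by
\[
\lesssim\sum_{d>Z}\tau(d)^{O(1)}\gcd(a,d)d^{-2}\lesssim Z^{-1/2},
\]
which is $O(Y^{-1}\int\Phi)$.

Expand the square and multiply by the $\Phi_\ell$ with $\ell\mid6pqr$. Each term is a $\GL_2(\widehat\Z)$-invariant function of $x$ modulo $e\Lambda$, for some integer $e\le Z^{O(1)}$. So it depends only on the subgroup of $\Lambda/e\Lambda$ generated by $x$. By M\"obius inversion over subgroups, the majorant is a combination of indicators of sets $\Lambda'^2$ with $[\Lambda:\Lambda']\le Z^{O(1)}$, and the coefficients have total size $Z^{O(1)}$.

Finally, $\mathcal K\backslash H(\A)/H(\Q)$ is a finite union of $H(\R)$-orbits of global lattices. Apply Lemma \ref{lequi} on each of them. The main term is the same each time, because $H(\A)$ preserves the measure on $\cX(\A)$. The error is $Z^{O(1)}E^{-c}=O(Y^{-1}\int\Phi)$. Together with \eqref{unfold}, this proves the proposition.\qed

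\section{The bilinear estimate}\label{sbil}
We use two known results. The first is the Davenport--Heilbronn theorem with local conditions \cite[Theorem 1.3]{BTT}: the mean of $h_3$ remains $\mu$ under conditions on $\Q(\sqrt D)\otimes\Q_\ell$ at the primes dividing an integer $e$, with an error $O(e^{O(1)}X^{5/6})$ in the sum. The second is the bound of Chan--Koymans--Pagano--Sofos \cite[Theorem 1.3]{CKPS}: for fixed $j$,
\begin{equation}\label{ckps}
\sum_{|D|\le X}\tau(D)^jh_3(D)\ll X(\log X)^{2^j-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tbil}]
Take $\delta\le\eta/4$. By linearity and convexity we may assume that each $\gamma_{r,p}$ takes values in $\{0,1\}$ and that $p$ lies in a fixed class modulo $8$. Set $\gamma_{r,p}(0):=0$.

Put $\tilde h:=\min(h^\flat,P^{1/4})$. By \eqref{bal}, Lemma \ref{ltail}, \eqref{ckps} and Cauchy--Schwarz,
\begin{equation}\label{disc}
\sum_{|D|\le6PN,\ (D,6)=1}\tau(D)^2\big(h^*(D)-\tilde h(D)\big)\ll P^{1-c}N(\log N)^{O(1)}.
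\end{equation}
Each $D$ arises from at most $\tau(D)^2$ triples $(r,p,n)$. So we may replace $h_3-\mu$ by $\tilde h-\nu$, where $\nu:=\mu-1$. Since $\psi(n)\gg1/\log N$, the square of the new sum is
\[
\ll N(\log N)^2\sum_r\sum_{r\mid n}\phi_0(n/N)\psi(n)\Big(\sum_p\gamma_{r,p}\Big(\Big(\frac np\Big)\Big)\big(\tilde h(pn)-\nu\big)\Big)^2.
\]
Expand the square. The terms $p=q$ contribute $O(P^{3/2}N\log N)$ to the double sum.

For $p\ne q$, fix the symbols $(n/p)$ and $(n/q)$, so that $n$ runs over a set $\cN$ as in \S\ref{scor}. Write $\psi(n)=\sum_{d\mid n}\mu_{\text{M\"ob}}(d)\prod_{\ell\mid d}(\ell+1)^{-1}$ and truncate at $d\le Y^2$. The Davenport--Heilbronn theorem with local conditions gives
\[
\sum_{n\in\cN}\phi_0(n/N)\psi(n)=\fM+O(N/Y),\qquad\sum_{n\in\cN}\phi_0(n/N)\psi(n)h^*(pn)=\nu\fM+O(N/Y),
\]
and likewise for $q$. Since $\tilde h\le h^\flat$, Theorem \ref{tcor} now yields
\[
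\sum_{n\in\cN}\phi_0\psi\cdot\big(\tilde h(pn)-\nu\big)\big(\tilde h(qn)-\nu\big)
\le O(N/Y)+\nu\sum_{n\in\cN}\phi_0\cdot\big((h^*-\tilde h)(pn)+(h^*-\tilde h)(qn)\big).
\]
An upper bound is enough, because the coefficients $\gamma$ are non-negative. Summing over $r,p,q$ and using \eqref{disc}, we find that the double sum is $O(P^{2-c}N(\log N)^{O(1)})$. The theorem follows after decreasing $\delta$.
\end{proof}

\section{The average 12-torsion}\label{sav}
\subsection{Regular discriminants}
Fix $t\ge2$; implied constants may depend on $t$ unless we say otherwise. Recall that $\#\cD_t^\pm(X)\asymp X(\log\log X)^{t-1}/\log X$. Put $y:=\exp((\log\log X)^3)$. Call $D\in\cD_t^\pm(X)$ \emph{regular} if
\[
p_1>y,\qquad p_{t-1}\le X^{\delta/4t},\qquad p_t>X^{1/2}.
\]

The upper bound sieve and \cite[Theorem 1.3]{BTT} give the following. For fixed $\alpha>0$ and squarefree $d\le X^\delta$,
\begin{equation}\label{sieve}
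\sum_Dh_3(D)\ll_\alpha\frac X{\varphi(d)\log X},
\end{equation}
where $D$ runs over the fundamental discriminants up to $X$ that are divisible by $d$ and have no other prime factor below $X^\alpha$.

Take $\alpha=\delta/4t$, and let $d$ be the product of the prime factors of $D$ below $X^\alpha$. If $D$ is irregular and $|D|>X^{2/3}$, then either $d$ has at most $t-2$ prime factors, or it has $t-1$ and one of them is at most $y$. Hence
\begin{equation}\label{irr}
\E_t^\pm\,\mathbf 1_{\text{irregular}}\,h_3\ll\mathcal E(X).
\end{equation}

\begin{lemma}\label{lsep}
Let $j<t$ and put $r:=|D|/p_jp_t$. For all functions $\beta_r,\gamma_r$ bounded by $1$,
\[
\sum_{D\ \mathrm{regular}}\beta_r(p_t)\,\gamma_r\big(p_j,(p_t/p_j)\big)\big(h_3(D)-\mu\big)\ll X(\log X)^{-2}.
\]
\end{lemma}

\begin{proof}
Take $p=p_j$ and $n=D/p$, and split both into dyadic ranges. The only condition that cannot be absorbed into $\beta_r$ or $\gamma_r$ is $p|n|\le X$. Perron's formula removes it at the cost of a factor $\log X$. Now apply Theorem \ref{tbil}, noting that $P\ge y/2$.
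\end{proof}

\subsection{Proofs of Theorems \ref{t12} and \ref{tpat}}
The patterns compatible with the sign are equidistributed in $\cD_t^\pm(X)$, as in \cite{Gerth}, with an error $O(\mathcal E(X))$. Indeed, on regular discriminants, a product of symbols containing some $(p_i/p_j)$ is a bilinear form in two variables larger than $y$, and its sum is negligible by the quadratic large sieve. The residues modulo $4$ are handled by the prime number theorem for progressions.

The indicator of a pattern has the shape required in Lemma \ref{lsep}, with $j=1$. Together with \eqref{irr}, this proves Theorem \ref{tpat}.

As $h_4=2^{t-1+r_4}$ depends only on the pattern, we obtain $\E_t^\pm h_{12}=\mu\,\E_t^\pm h_4+O(\mathcal E(X))$. It remains to compute $\E_t^\pm h_4$. For $S\subset\{1,\dots,t\}$ let $d_S$ be the product of the prime discriminants $p_i^*$ with $i\in S$. By the theorem of R\'edei and Reichardt \cite[\S4]{St}, $2^{r_4+1}$ is the number of $S$ such that
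\[
(d_S/p_j)=1\quad(j\notin S),\qquad(d_{S^c}/p_i)=1\quad(i\in S).
\]
Let $S$ be proper and non-empty. The only relation among these $t$ symbols is that their product is $-1$ if $d_S$ and $d_{S^c}$ are both negative, and $1$ otherwise. The first case never occurs for $D<0$, and it occurs half of the time for $D>0$. So the mean of $2^{r_4+1}$ over patterns is $2+(2^t-2)2^{1-t}$ for $D<0$ and $2+(2^t-2)2^{-t}$ for $D>0$.

The corresponding means of $h_4$ are $2^t-1$ and $3\cdot2^{t-2}-\frac12$. Multiplying by $2$ and by $4/3$ gives Theorem \ref{t12}.\qed

\subsection{The 8-rank: proof of Theorem \ref{t24}}
We recall the theory of R\'edei symbols from Stevenhagen \cite[Theorem 1.1, \S4 and \S7]{St}. The symbol $[d,e,m]\in\mathbb F_2$ is defined when its arguments have pairwise trivial Hilbert symbols and the discriminants of the three quadratic fields have no common factor. It is additive in each argument.

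The left and right kernels of the R\'edei matrix are subspaces of $\mathbb F_2^t$ of dimension $r_4+1$. View their elements as discriminants $d\mid D$ and as positive divisors $m\mid D$ respectively. Then $r_4-r_8$ is the rank of the pairing $(d,m)\mapsto[d,D/d,m]$. The value of the pairing is unchanged by $d\mapsto D/d$. It is also unchanged by $m\mapsto-D/m$, because the class of $(\sqrt D)$ is the Frobenius at infinity.

Call two indices \emph{twins} if every vector in either kernel has equal coordinates at them. Fix a pattern in which $t$ has a twin $j<t$. By the two symmetries, we may take every $d$ and $m$ prime to $p_jp_t$. They then depend only on $r=|D|/p_jp_t$ and on the pattern.

Fix $r$, and write $e(p_j,p_t):=D/d$. The conditions for $[d,e(p_j,p_t),m]$ to be defined do not involve $(p_t/p_j)$. So for any fixed pair $(p_j',p_t')$ that gives the same pattern, additivity yields
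\[
[d,e(p_j,p_t),m]=[d,e(p_j,p_t'),m]+[d,e(p_j',p_t),m]+[d,e(p_j',p_t'),m].
\]
Thus the pairing is a function of $(r,p_j)$ plus a function of $(r,p_t)$, and each takes $O_t(1)$ values. Hence $F(r_4,r_8)$, restricted to this pattern, is a combination of $O_t(1)$ functions as in Lemma \ref{lsep}. So this pattern contributes $o(1)$.

It remains to treat the patterns in which $t$ has no twin. From here on the implied constants are absolute. At most $4^{r_4+1}$ indices have no twin, and the uniform distribution on patterns is invariant under permuting the indices. By Theorem \ref{tpat}, the remaining patterns therefore contribute $O(1/t)$ times the mean of $16^{r_4}$.

This mean is bounded. Delete the last row and column of the R\'edei matrix. The resulting matrix has size $n=t-1$ and corank at least $r_4$. Given the residues modulo $4$, it is a fixed matrix plus a uniformly random symmetric one. It kills a given subspace of dimension $s$ with probability at most $2^{-sn+s(s-1)/2}$, and there are at most $4\cdot2^{s(n-s)}$ such subspaces. So $r_4\ge s$ has probability at most $4\cdot2^{-s(s+1)/2}$.

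This proves the first assertion. For the second, take $F=2^{r_4+r_8}=h_8/2^{t-1}\ge1$.\qed

\subsection{A set of positive density: proof of Theorem \ref{tpos}}
Take $\delta_0:=\delta/2$ and write $|D|=dp'$, where $p'>X^{1-\delta_0}$ is prime. The lower bound follows from $h_4(D)\ge\tau(d)$ and the prime number theorem.

We have $h_4(D)\le\tau(d)^2$. By \eqref{sieve}, the $D$ for which $d$ has no prime factor above $y$ contribute $O(X(\log y)^4/\log X)$ to $\sum h_{12}(D)$. For the other $D$, write $d=rp$ with $p>y$ the largest prime factor of $d$. By \eqref{ckps}, the terms with $\tau(r)>(\log X)^7$ contribute $O(X)$.

For each remaining $r$, split the sum according to $p\bmod4$, the symbols $(p/\ell)$ for $\ell\mid r$, and $(p'/p)$. There are $O((\log X)^7)$ cases. In each of them $h_4(D)$ depends only on $r$ and $p'$, and it is $O((\log X)^{14})$. As in Lemma \ref{lsep}, Theorem \ref{tbil} shows that these terms contribute $O(X(\log X)^{O(1)}y^{-\delta})$ to $\sum h_4(D)(h_3(D)-\mu)$.\qed

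\begin{thebibliography}{99}\small
\bibitem{BF} K. Belabas and \'E. Fouvry, \emph{Sur le 3-rang des corps quadratiques de discriminant premier ou presque premier}, Duke Math. J. 98 (1999).
\bibitem{BTT} M. Bhargava, T. Taniguchi and F. Thorne, \emph{Improved error estimates for the Davenport--Heilbronn theorems}, Math. Ann. 389 (2024); arXiv:2107.12819.
\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of M\"obius from horocycle flows}, in: From Fourier analysis and number theory to Radon transforms and geometry, Springer, 2013.
\bibitem{CKPS} S. Chan, P. Koymans, C. Pagano and E. Sofos, \emph{6-torsion and integral points on quartic threefolds}, 2024.
\bibitem{CL} H. Cohen and H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984.
\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A 322 (1971).
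\bibitem{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009); arXiv:0708.4040.
\bibitem{EV} J. Ellenberg and A. Venkatesh, \emph{Local-global principles for representations of quadratic forms}, Invent. Math. 171 (2008).
\bibitem{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the 4-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007).
\bibitem{Gerth} F. Gerth III, \emph{The 4-class ranks of quadratic fields}, Invent. Math. 77 (1984).
\bibitem{Hai} D. Haile, \emph{On the Clifford algebra of a binary cubic form}, Amer. J. Math. 106 (1984).
\bibitem{HBP} D. R. Heath-Brown and L. B. Pierce, \emph{Averages and moments associated to class numbers of imaginary quadratic fields}, Compos. Math. 153 (2017).
\bibitem{Hee} N. Heerema, \emph{An algebra determined by a binary cubic form}, Duke Math. J. 21 (1954).
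\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
\bibitem{KLST} P. Koymans, R. J. Lemke Oliver, E. Sofos and F. Thorne, \emph{Asymptotics for $6$-torsion and $D_6$-extensions}, arXiv:2512.21920.
\bibitem{KPS} P. Koymans, C. Pagano and E. Sofos, \emph{Elliptic fibrations and $3\cdot2^k$}, 2024.
\bibitem{Ono} T. Ono, \emph{On the relative theory of Tamagawa numbers}, Ann. of Math. 82 (1965).
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).
\bibitem{Smith} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, 2022.
\bibitem{St} P. Stevenhagen, \emph{Redei reciprocity, governing fields, and negative Pell}, Math. Proc. Cambridge Philos. Soc. 172 (2022); arXiv:1806.06250.
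\bibitem{TT} T. Taniguchi and F. Thorne, \emph{Levels of distribution for sieve problems in prehomogeneous vector spaces}, Math. Ann. 376 (2020).
\bibitem{Weil} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.
\end{thebibliography}
\end{document}
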